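\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Ical}{\mathcal I}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\zz}{|z|_+}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}

\title[KdV for stationary random fields]{Global KdV dynamics of stationary
random fields: Well-posedness at the endpoint $H^{-1}$ and the
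thermodynamic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the global Korteweg--de Vries flow on the line for every
stationary random field with finite variance in $H^{-1}_{\rm loc}$, and for
every stationary random measure with finite first moment. We assume no
boundedness, independence or mixing, and the law need not be invariant in
time. The exponent $-1$ is optimal. The flow depends continuously on the data
and is the thermodynamic limit of the periodic flows. The proof combines
compactness, obtained from a conserved energy per unit length, with a
uniqueness theorem that compares linear Lax propagators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A homogeneous random wave field is a random distribution $q$ on $\R$ whose law
is invariant under translations. We study such fields under the
Korteweg--de Vries (KdV) evolution. The equation and its Lax operator are
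\begin{equation}\label{eq:kdv}
 \partial_tq=-q'''+6qq',\qquad L_q=-\partial_x^2+q .
\end{equation}
Stationary data are the starting point of the theory of integrable turbulence
\cite{Zak}. The standard examples are Gaussian processes, Poisson sums of
pulses and white noise. Their samples are typically unbounded in every
uniformly local norm, and the spectrum of $L_q$ often fills the real line.

The periodic and decaying problems are globally well-posed in $H^{-1}$
\cite{KT,KV}, and this exponent cannot be lowered \cite{Mol}. For stationary
data that are not periodic, the literature contains three kinds of results.
Quasi-periodic data have local solutions \cite{Tsu,Sch}, and global ones if
they are small, analytic and Diophantine \cite{DG}; bounded solutions are
unique, but may lose almost periodicity \cite{CKV}. Next, Kotani \cite{Kot}
obtained global classical solutions for ergodic data with many bounded
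derivatives. His construction now covers $W^{5,\infty}(\R)$ \cite{Zh} and,
under conditions on the Weyl functions, operators that are not bounded below
\cite{KKZ}. Finally, rough unbounded data have been treated for particular
invariant laws: white noise by Killip--Murphy--Vi\c san \cite{KMV}, whose flow
is mixing \cite{ZL}, and Miura images of Gibbs measures in \cite{FKV}. Even for
white noise, \cite{KMV} leaves open whether the periodic solutions converge as
the period grows.

These results suggest the following question. Does every stationary field of
finite variance have a global KdV evolution?

We show that it does, at the optimal regularity. If $q$ is stationary and
\[
 \E\|q\|_{H^{-1}(-2,2)}^2<\infty
 \qquad\text{or}\qquad \E\,|q|([0,1])<\infty,
\]
then Theorem~\ref{thm:main} gives an evolution $S_tq$ for all $t\in\R$. It is
characterized intrinsically, it is continuous in $(t,q)$, and it is the limit
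of smooth periodic solutions. In particular, \emph{every} stationary Gaussian
field with values in $H^{-1}_{\rm loc}$ is covered. If $\E q(0)^2<\infty$, the
evolution solves \eqref{eq:kdv} in distributions and conserves this quantity.

There are two difficulties. The field has arbitrarily large peaks, so no
expansion about $q=0$ is valid on the whole line, and without an invariant law
we know little about these peaks at later times. Also, a structure of size
$k^{-1}$ travels at speed $k^2$. With an $H^{-1}$ bound alone we cannot control
the expected currents in the local conservation laws.

Our strategy is taken from the work of Nam, Zhu and Zhu \cite{NZZ} on the
classical-field limit of Bose gases. They prove convergence of generators,
derive compactness from bounds on one-time marginals, and identify the limit by
a uniqueness theorem valid in the weak class that compactness provides. For
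uniqueness they regard two trajectories as \emph{linear} evolutions with
prescribed potentials, and compare the propagators outside an exceptional set
that does not depend on the potentials. We follow this scheme, although none of
their estimates applies here. An energy bound replaces domination by a Gibbs
measure, and the linear evolutions are those of the Lax pair. There are five
steps.

\emph{Step 1: A conserved energy per unit length.}
For periodic potentials we show that an $H^{-1}+L^1$ energy per unit length is
comparable to a spectral invariant. The constants depend neither on the period
nor on the size of the potential. The proof starts from identities of
Johnson--Moser \cite{JM} and Kotani \cite{Kot84}.

\emph{Step 2: Uniqueness.}
The Lax propagator is an entire matrix function of the spectral parameter which
maps Weyl solutions to Weyl solutions; this viewpoint appears in
\cite{Ryb,Rem,Kot}. We define a solution by this property and a growth
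condition. For two solutions with the same datum, the quotient of the
propagators has minimal growth. A Phragm\'en--Lindel\"of argument in the
tradition of \cite{dB,Ben} then shows that the solutions agree.

\emph{Step 3: Truncated generators.}
We approximate the KdV vector field by contour integrals of the commuting
vector fields of \cite{KV,KMV}. The weight on the contour is chosen so that the
free dispersion relation is reproduced exactly below frequency $k$. The
remaining current is bounded by the part of the conserved energy near
frequency $k$.

\emph{Step 4: Descent through the scales.}
The bound of Step~3 is useful only at spectral parameters of size $k^2$. A
subharmonicity argument transfers it to lower energies, one dyadic scale at a
time. The errors add linearly, which is what allows us to reach the endpoint.

\emph{Step 5: Compactness and identification.}
By Steps 1, 3 and 4, the laws of periodic solutions are tight, and their limits
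satisfy the definition of Step~2. Uniqueness makes the limit a function of the
datum and gives convergence in probability, as in \cite{GK}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:setting} contains the definitions and main results, and
Section~\ref{sec:local} collects local estimates. Section~\ref{sec:energy}
constructs the conserved energy. Section~\ref{sec:links} proves uniqueness and
the descent lemma. Section~\ref{sec:flows} estimates the Lax propagators of
periodic solutions, and Section~\ref{sec:limit} passes to the limit.
Appendix~\ref{app} compares our solutions with earlier ones.

\section{Setting and main results}\label{sec:setting}

The letters $k,l$ denote dyadic numbers $1,2,4,\dots$, and primes denote
derivatives in $x$. Constants $C$, including those in exponents, are absolute
unless stated otherwise. We write $B_R=\{z\in\C:|z|<R\}$ for $0<R\le\infty$.

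\subsection{Stationary fields and their energy}

Let $\X=H^{-1}_{\rm loc}(\R;\R)$ and $\tau_yq=q(\cdot+y)$. A \emph{stationary
field} is an $\X$-valued random variable whose law is invariant under every
$\tau_y$. With $\Theta(y)=\min\{|y|,|y|^2\}$, define the local energies
\[
 e_k(q)=\inf\Big\{\int_{-2}^2\big(u^2+k^2\Theta(v/k^2)\big)\dd x:\
 q=u'+v\text{ on }(-2,2),\ u\in L^2,\ v\in L^1\Big\}.
\]
The function $\sqrt\Theta$ is subadditive, hence so is $\sqrt{e_k}$. Since
$e_k(q)\le e_1(q)\le\|q\|^2_{H^{-1}(-2,2)}$, each $e_k$ is continuous on $\X$,
and $e_k(q)\downarrow0$ as $k\to\infty$. For a measure we also have
$e_1(q)\le|q|([-2,2])$. As $\Theta$ is comparable to a convex function,
Jensen's inequality holds for it up to a constant.

A stationary field is \emph{admissible} if $\E e_1(q)<\infty$. This includes
both classes named in the Introduction; Gaussian fields in $\X$ are admissible
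by Fernique's theorem. Admissible fields $q_j$ \emph{converge in energy} to $q$
if $q_j\to q$ in probability in $\X$ and the variables $e_1(q_j)$ are uniformly
integrable.

\subsection{Weyl solutions and links}

For $z\in\C\setminus\R$ we write
\[
 z=-\kappa^2,\quad\Ree\kappa>0,\qquad \zz=1+|z|,\qquad
 \vartheta=\zz/|\Imm z|.
\]
Both $\Ree\kappa$ and $|\Imm\kappa|$ are at least $\zz^{1/2}/(2\vartheta)$.

We use Weyl theory for potentials in $\X$; see \cite{EGNT}. Let $u$ be the
primitive of $q$ with $\int_0^1u=0$. The \emph{coordinates} of a solution of
$L_q\psi=z\psi$ are the values of $(\psi,\psi'-u\psi)$ at $0$. The corresponding
basis $y=(y_1,y_2)$ is entire in $z$, real for real $z$, and continuous in $q$
with values in $H^1_{\rm loc}$. Let $\X_0\subset\X$ be the Borel set of
potentials that are in the limit point case at both ends. Every stationary
field lies in $\X_0$ almost surely (Lemma~\ref{lem:lp}). For $q\in\X_0$, let
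$g(x;z)$ be the diagonal Green function of $L_q$. The solutions that are square
integrable at $\pm\infty$ are the multiples of
\begin{equation}\label{eq:weyl}
 \psi_\pm(x;z)=\sqrt{g(x;z)}\,
 \exp\Big(\mp\int_0^x\frac{\dd x'}{2g(x';z)}\Big),
 \qquad \psi_+\psi_-'-\psi_+'\psi_-=1 .
\end{equation}
Objects attached to a second potential $\tilde q$ carry a tilde.

\begin{definition}\label{def:link}
Let $q,\tilde q\in\X_0$. A link from $q$ to $\tilde q$ on $B_R$ is a family of
linear maps $T(z)$, from the solutions of $L_q\psi=z\psi$ to those of
$L_{\tilde q}\psi=z\psi$, whose matrix is analytic in $B_R$ and real for real
$z$, and such that
\[
 T(z)\psi_\pm=\lambda(z)^{\mp1}\tilde\psi_\pm,\qquad z\in B_R\setminus\R,
\]
for some $\lambda(z)\ne0$. Its phase is $\ell=\log|\lambda|$. We call
$\tilde q$ a KdV evolution of $q$ at time $t$ if there is a link on $\C$ with
\begin{equation}\label{eq:evolution}
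 |\ell(z)-4t\Ree(z\kappa)|\le\vartheta^p\,\zz^{1/2}\,\varpi(|z|),
 \qquad z\in\C\setminus\R,
\end{equation}
for some $p<\infty$ and some bounded function $\varpi$ tending to $0$ at
infinity.
\end{definition}

Links have determinant one. They can be inverted and composed, and phases add.
For a smooth solution of \eqref{eq:kdv}, the link is the propagator of
$\partial_t\psi=(2q+4z)\psi'-q'\psi$. When $q=0$ its phase is
$4t\Ree(z\kappa)$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $q$ be an admissible stationary field.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item For each $t\in\R$, almost surely $q$ has exactly one KdV evolution $S_tq$
at time $t$. It is a measurable function of $q$ and commutes with translations.
It is admissible, and
\[
 \E e_k(S_tq)\le C\,\E e_k(q)\qquad\text{for all $k$ and $t$}.
\]
For all $t,t'$ we have $S_{t+t'}q=S_tS_{t'}q$ almost surely.
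\item If $q_j\to q$ in energy and $t_j\to t$, then $S_{t_j}q_j\to S_tq$ in
energy.
\item On smooth periodic functions, $S_t$ is the classical KdV flow. On an
extension of the probability space, $q$ is a limit in energy of stationary
fields with smooth periodic samples.
\end{enumerate}
\end{theorem}

Thus $S_t$ is the unique continuous extension of the classical periodic flow.
Random translates of a periodic function are stationary, so by \cite{Mol} there
is no such extension below $H^{-1}$. When the square of the field is defined,
the equation holds in the usual sense.

\begin{theorem}\label{thm:L2}
Let $q$ be stationary with $\E\int_0^1q^2<\infty$. Then $t\mapsto S_tq$ is
continuous in $L^2(\Omega;L^2_{\rm loc})$ and conserves $\E\int_0^1q^2$. A
jointly measurable version almost surely solves \eqref{eq:kdv} in
$\mathcal D'(\R^2)$.
\end{theorem}

For example, this applies to $q(x)=F(\phi+x\nu)$, with $\phi$ uniform on
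$\mathbb T^d$, for every real $F\in L^2(\mathbb T^d)$ and every $\nu\in\R^d$. We
also obtain the thermodynamic limit of all multi-time statistics.

\begin{corollary}\label{cor:thermo}
Let $q_N$ be stationary fields with periodic samples, converging in law to $q$,
with $e_1(q_N)$ uniformly integrable. Let $q_N(t)$ be the periodic solutions of
\cite{KT}. Then, for all $t_1,\dots,t_J\in\R$,
\[
 (q_N(t_1),\dots,q_N(t_J))\longrightarrow(S_{t_1}q,\dots,S_{t_J}q)
 \quad\text{in law}.
\]
In particular, if the law of each $q_N$ is invariant in time, so is that
of $q$.
\end{corollary}

The identification of the limit rests on the following deterministic statement.

\begin{theorem}\label{thm:unique}
For every $q\in\X_0$ and $t\in\R$, there is at most one KdV evolution of $q$ at
time $t$.
\end{theorem}

In Appendix~\ref{app} we check that spatially stationary classical solutions,
and the white noise solutions of \cite{KMV}, agree with $S_t$. By
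Theorem~\ref{thm:main}(ii), the periodic solutions with periodized white noise
data therefore converge in probability to those of \cite{KMV}.

Two limitations should be stated. The null set in Theorem~\ref{thm:main}(i)
may depend on $t$, and we do not claim that paths are continuous almost surely.
We also do not claim uniqueness among all distributional solutions in
Theorem~\ref{thm:L2}.

\subsection{Outline of the proof}

A \emph{smooth periodic field} is a stationary field whose samples are smooth
and have a common period. Its classical evolution is denoted by $q(t)$. The
proof has three ingredients.

\begin{description}[leftmargin=3.2em,labelwidth=2.4em,style=multiline]
\item[\textup{(E)}] \emph{Energy bound.} Smooth periodic fields satisfy
$\E e_k(q(t))\le C\,\E e_k(q)$. This follows from
Proposition~\ref{prop:energy}.
\item[\textup{(P)}] \emph{Phase bound.} With high probability they satisfy
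\eqref{eq:evolution}, with a function $\varpi$ that does not depend on the
period. This is Proposition~\ref{prop:phase}.
\item[\textup{(U)}] \emph{Uniqueness.} This is Theorem~\ref{thm:unique}, proved
in Section~\ref{sec:links}.
\end{description}

By (E), the laws of the pairs $(q,q(t))$ are tight. Condition
\eqref{eq:evolution} is closed for fixed $p$ and $\varpi$, so (P) passes to
limit points. By (U), every limit point is carried by the graph of one and the
same map.

\section{Local estimates}\label{sec:local}

We first estimate the Weyl functions in terms of the potential on a bounded
interval, allowing polynomial losses in $\vartheta$. We then recall why such
losses are harmless, and record some properties of the energy.

\subsection{Weyl functions}

For $q\in\X_0$ put $m_\pm=\pm\psi_\pm'/\psi_\pm$, $r_\pm=m_\pm+\kappa$ and
$s=r_++r_-$. Then
\begin{equation}\label{eq:riccati}
 q=\pm r_\pm'-2\kappa r_\pm+r_\pm^2,\qquad
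 \frac1g=2\kappa-s,\qquad \frac{g'}g=r_+-r_- .
\end{equation}
If $q=u'+v$ on an interval, then $n_\pm=m_\pm\mp u$ is absolutely continuous
there. For fixed $x$, both $n_\pm$ and $g$ are Herglotz functions of $z$. By the
Schwarz--Pick lemma, every Herglotz function $h$ satisfies
\begin{equation}\label{eq:harnack}
 |h(z)|\le\frac{(|z|+|\zeta|)^2}{|\Imm z\,\Imm\zeta|}\,|h(\zeta)|,
 \qquad |\partial_zh(z)|\le\frac{\Imm h(z)}{\Imm z},
\end{equation}
and the first inequality also holds for $\Imm h$. Set
$\varrho_\pm=(n_\pm+\kappa)/(n_\pm-\kappa)$. Since $n_\pm$ and $-\kappa$ lie in
the same half-plane, $|\varrho_\pm|\le5\vartheta$ for every potential.
Equation \eqref{eq:riccati} becomes
\begin{equation}\label{eq:rho}
 \pm\varrho_\pm'=2\kappa\varrho_\pm\mp u(1-\varrho_\pm^2)
 -\frac{v-u^2}{2\kappa}(1-\varrho_\pm)^2 .
\end{equation}

\begin{lemma}\label{lem:local}
There is an absolute $C_0\ge1$ with the following property. Let $q\in\X_0$, let
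$q=u'+v$ on $(-2,2)$, let $M\ge2+\int_{-2}^2(u^2+|v|)$, and put
$\Lambda=(M\vartheta)^{C_0}$. Then, on $[-1,1]$,
\begin{gather}
 |n_\pm+\kappa|+\Big|\frac1{2g}-\kappa\Big|\le\Lambda\zz^{1/4},\qquad
 \Lambda^{-1}\le\zz^{1/2}|g|\le\Lambda,\label{eq:local}\\
 \|r_\pm\|_{L^2(-1,1)}\le C\vartheta^{C_0}\|u\|_{L^2}+\Lambda\zz^{-1/4}.
 \label{eq:localL2}
\end{gather}
For a suitable decomposition one may take $M=M(q):=7+e_1(q)$.
\end{lemma}

\begin{proof}
Integrating \eqref{eq:rho} from $x\pm1$ to $x$ gives
\[
 |\varrho_\pm(x)|\le C\vartheta^2\Big(\ee^{-2\Ree\kappa}
 +\int_{-2}^2\ee^{-2|x-x'|\Ree\kappa}
 \Big(|u|+\frac{u^2+|v|}{|\kappa|}\Big)\dd x'\Big).
\]
For $|z|\ge1$ the right side is at most $CM\vartheta^3\zz^{-1/4}$. By Young's
inequality its $L^2$ norm is at most
$C\vartheta^4(\|u\|_{L^2}\zz^{-1/2}+M\zz^{-3/4})$. If
$\zz\ge(8CM\vartheta^3)^4$, then $|\varrho_\pm|\le1/8$, and the claims follow
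from $n_\pm+\kappa=-2\kappa\varrho_\pm/(1-\varrho_\pm)$ and $1/g=-n_+-n_-$.
Otherwise $\zz$ is bounded by a power of $M\vartheta$. So are $|n_\pm|$ and
$|g|^{\pm1}$, by \eqref{eq:harnack} and the first case at $\zeta=\ii C'M^4$.
\end{proof}

\begin{lemma}\label{lem:lp}
A stationary field lies in $\X_0$ almost surely. For fixed $z\notin\R$, the
solutions $\psi_\pm$ and their coordinates depend continuously on $q\in\X_0$.
\end{lemma}

\begin{proof}
The Gram determinant of $y_1,y_2$ in $L^2(j,j+1)$ is positive and is unchanged
by unimodular changes of basis. It is therefore a stationary sequence in $j$.
By recurrence it does not tend to zero as $j\to\pm\infty$, which gives the first
claim. If $q_j\to q$ in $\X_0$, the values $n_\pm(0)$ for $q_j$, taken with the
normalized primitive and $v=0$, are bounded by Lemma~\ref{lem:local}. We have
$\int_0^\infty|y_1+n_+(0)y_2|^2=\Imm n_+(0)/\Imm z$, and similarly at
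$-\infty$. By Fatou's lemma, every limit point is the Weyl coefficient of $q$.
\end{proof}

The next lemma is a special case of Domar's theorem \cite{Dom}.

\begin{lemma}\label{lem:domar}
If $h\ge0$ is subharmonic in $B_R$ and $h(z)\le A(R/|\Imm z|)^p$ with $p\ge1$,
then $h\le C_pA$ on $B_{R/2}$.
\end{lemma}

\begin{proof}
We may assume $R=A=1$ and, after shrinking the disc slightly, that $h$ is
bounded. Let $\gamma=1/(2p)$ and $H=\sup(1-|z|)^{2/\gamma}h(z)$. Then
$\iint h^\gamma\le C$. The mean value inequality on the disc of radius
$(1-|z|)/2$ about $z$ gives $H\le C_pH^{1-\gamma}$.
\end{proof}

\subsection{Compactness and periodic approximation}

We write $\av f$ for the mean of a periodic function. For smooth periodic $q$,
let $\Ecal_k(q)$ be the infimum of $\av{u^2+k^2\Theta(v/k^2)}$ over
decompositions $q=u'+v$ in which $u$ and $v$ have a common period.

\begin{lemma}\label{lem:energy}
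\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.2em]
\item A family of stationary fields satisfies $\lim_k\sup\E e_k=0$ if and only
if it is tight in $\X$ and $e_1$ is uniformly integrable.
\item Smooth periodic fields satisfy
$C^{-1}\E e_k(q)\le\E\Ecal_k(q)\le C\,\E e_k(q)$.
\item If $q$ is admissible, there are smooth periodic fields $q_N\to q$ in
probability, on an extended probability space, with
$\E e_k(q_N)\le C\,\E e_k(q)$ and $\E\int_0^1q_N^2\le\E\int_0^1q^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $|v|\le k^2+k^2\Theta(v/k^2)$. Hence $e_1\le e_k+4k^2$, and on
$(-2,2)$ the potential lies within $H^{-1}$ distance $2\sqrt{e_k}$ of the $L^1$
ball of radius $4k^2+2e_k$. Such balls are precompact in $H^{-1}(-2,2)$. With
stationarity, this proves one implication. The other follows from Dini's
theorem and $e_k\le e_1$.

(ii) The first inequality follows by restriction. For the second, glue local
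decompositions with a periodic partition of unity at unit scale, using
\[
 \chi(u'+v)=(\chi u)'+\chi v-\chi'u,\qquad
 k^2\Theta(\chi'u/k^2)\le|\chi'u|^2 .
\]

(iii) Let $0\le\chi_N\le1$ be smooth, supported in $(0,N)$, equal to one on
$[1,N-1]$, with $|\chi_N'|\le2$. Let $Y$ be uniform on $[0,1]$ and independent
of $q$. Let $q_N$ be the $N$-periodization of $(\tau_{NY}\chi_N)q$, mollified at
scale $1/N$. Since $\tau_{-NY}q$ is independent of $Y$, the field $q_N$ is a
uniform translate of a periodic function, and so is stationary. It converges to
$q$ in probability. The bounds follow from the gluing in (ii) and Jensen's
inequality.
\end{proof}

\section{A conserved energy per unit length}\label{sec:energy}

In this section $q$ is smooth and periodic, and constants depend neither on $q$
nor on its period. We introduce a Herglotz function determined by the Floquet
exponent. We show that it controls the Weyl functions at each scale, and then
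that it controls the energy.

\subsection{The Floquet exponent}

Let $w=\av{m_+}=\av{m_-}$. We use two classical identities \cite{JM}:
$\av g=\partial_zw$, and $\Imm w(\xi+\ii0)=\pi\mathcal N(\xi)$ for real $\xi$,
where $\mathcal N$ is the integrated density of states. Averaging
\eqref{eq:riccati} gives
\[
 \Phi(z):=\av{r_\pm^2}=\av q+2\kappa(w+\kappa).
\]
By \eqref{eq:rho} with $u=0$, $r_\pm=O(|z|^{-1/2})$ on the imaginary axis. Hence
$\av q$, and therefore $\Phi$, is determined by $w$.

For $\Imm z>0$ put $b_\pm=\Imm m_\pm$ and $b_0=-\Imm\kappa$, so that
$\Imm z=2b_0\Ree\kappa$. The imaginary part of the Riccati equation is
$\pm b_\pm'+2b_\pm\Ree m_\pm=-\Imm z$. Dividing by $b_\pm$ gives Kotani's
identity $\av{\Imm z/b_\pm}=-2\Ree w$. Together with $\av{b_\pm}=\Imm w$ and
$s^2g=4\kappa^2g-4\kappa+1/g$, this yields
\begin{equation}\label{eq:coercive}
 \frac{\Imm\Phi}{\Imm z}=\av{\mathfrak b_\pm},\quad
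 \mathfrak b_\pm:=\frac{(b_\pm-b_0)^2}{b_\pm b_0},
 \qquad\text{and}\qquad \av{s^2g}=2\kappa\,\partial_z\Phi .
\end{equation}
So $\Phi$ is Herglotz or zero. As it is $O(|z|^{-1})$ on the imaginary axis,
$\Phi(z)=\int(\xi-z)^{-1}\dd\mathfrak m(\xi)$ for a finite positive measure
$\mathfrak m$. On $(-\infty,0)$ this measure has density
$2|\xi|^{1/2}\mathcal N(\xi)$. Define
\[
 \Ical_k=\int\frac{\dd\mathfrak m(\xi)}{k^2+|\xi|},\qquad
 \Delta_k=\Imm\Phi(\ii k^2),\qquad
 \widetilde\Delta_k=\sum_{l\ge k}\frac kl\,\Delta_l .
\]
These quantities depend only on $w$, and
\begin{equation}\label{eq:sum}
 |\Phi(\ii k^2)|+\sum_{l\ge k}\widetilde\Delta_l\le C\Ical_k .
\end{equation}
We shall often reduce to $k=1$ by the scaling $q\mapsto k^{-2}q(\cdot/k)$,
$z\mapsto z/k^2$.

\begin{lemma}\label{lem:deviation}
Let $0<\theta\le1$, and let $z$ and $\zeta$ lie in
$\{\theta k^2\le|\Imm z|\le|z|\le k^2/\theta\}$. Then
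\begin{align}
 k^2\big\langle\Theta\big((r_\pm(z)-r_\pm(\zeta))/k\big)\big\rangle
 &\le C\theta^{-C}\Delta_k,\label{eq:dev1}\\
 k^2\big\langle\Theta(s(z)/k)\big\rangle
 &\le C\theta^{-C}\widetilde\Delta_k.\label{eq:dev2}
\end{align}
\end{lemma}

\begin{proof}
Let $k=1$. We have $\Imm r_\pm=b_\pm-b_0$ and
$\Theta((b_\pm-b_0)/b_0)\le2\mathfrak b_\pm$. By \eqref{eq:coercive} and
\eqref{eq:harnack}, $\av{\Theta(\Imm r_\pm(z))}\le C\theta^{-C}\Delta_1$. For
$\Imm z>0$, take the hyperbolic circle about $\ii$ whose radius exceeds the
distance to $z$ by one. The Schwarz formula bounds $|r_\pm(z)-r_\pm(\ii)|$ by
$C\theta^{-C}$ times the average of $|\Imm r_\pm|$ over this circle. Jensen's
inequality and $r_\pm(\bar z)=\overline{r_\pm(z)}$ now give \eqref{eq:dev1}.

For \eqref{eq:dev2}, first take $z=\ii$ and write $s^2g=f(s)$, where
$f(s)=s^2/(2\kappa-s)$. For real $c$,
\[
 \Imm f(c)=\frac{2b_0c^2}{|2\kappa-c|^2}\ge C^{-1}\min\{1,c^2\}.
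\]
Put $\mathfrak b=\mathfrak b_++\mathfrak b_-$. Where $|\Imm s|\le b_0$, we have
$|f(s)-f(\Ree s)|\le C|\Imm s|\min\{1,|s|\}$ and $|\Imm s|^2\le C\mathfrak b$.
Elsewhere $\mathfrak b\ge C^{-1}$ and
$|\Imm f(s)|\le C(1+b_++b_-+1/b_+)\le C\mathfrak b$. In both cases
$\min\{1,|s|^2\}\le C\Imm f(s)+C'\mathfrak b$. Average, use \eqref{eq:coercive}
and \eqref{eq:harnack}, and rescale. With $s_l=s(\ii l^2)$, we get
\begin{equation}\label{eq:truncated}
 \av{\min\{l^2,|s_l|^2\}}\le C\Delta_l .
\end{equation}
Stopping at the first $l$ with $|s_l|\le l$ shows that
\[
 |s_1|\1_{\{|s_1|>1\}}\le\sum_{l\ge1}\1_{\{|s_l|>l\}}\big(2l+|s_l-s_{2l}|\big).
\]
By \eqref{eq:truncated} and \eqref{eq:dev1}, the mean of the right side is at
most $C\sum_l\Delta_l/l$. This proves \eqref{eq:dev2} at $z=\ii$, and
\eqref{eq:dev1} extends it to the other $z$.
\end{proof}

\subsection{Comparison with the energy}

\begin{proposition}\label{prop:energy}
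For every smooth periodic $q$ and every $k$,
\[
 C^{-1}\Ecal_k(q)\le\Ical_k\le C\Ecal_k(q).
\]
\end{proposition}

\begin{proof}
By scaling we take $k=1$.

\smallskip\noindent\emph{Step 1: the upper bound.}
Let $q=u'+v$ be a periodic decomposition and put
$\Ecal=\av{u^2+\Theta(v)}$. Write $v_1=v\1_{\{|v|\le1\}}$, $v_2=v-v_1$ and
$\varrho=\varrho_+(\ii)$. By \eqref{eq:rho} and $|\varrho|\le C$,
\[
 |\varrho|^2\le C\big(\ee^{-|\cdot|}*(|u|+|v_1|)\big)^2
 +C\,\ee^{-|\cdot|}*(u^2+|v_2|),
\]
so $\av{|\varrho|^2}\le C\Ecal$. The function $n_+-\kappa$ stays in the upper
half-plane, and
\[
 \big(\log(n_+-\kappa)\big)'
 =-r_+-\frac{(v-u^2)(1-\varrho)}{2\kappa}-u\varrho .
\]
Averaging gives $\Phi(\ii)=\av{u^2+(v-u^2-2\kappa u)\varrho}$, whence
$|\Phi(\ii)|\le C\Ecal$.

As quadratic forms, $L_q+1\ge-\frac12\partial_x^2-2u^2-|v_2|$. The critical
Lieb--Thirring inequality of Weidl \cite{Wei} states that the negative
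eigenvalues of $-\partial_x^2-V$ satisfy $\sum|\xi_j|^{1/2}\le C\int|V|$.
Applied on long intervals, it gives
\[
 \int_{-\infty}^{-1}\frac{\dd\mathfrak m(\xi)}{|\xi|}
 \le2\int_{-\infty}^{-1}|\xi+1|^{-1/2}\mathcal N(\xi)\,\dd\xi\le C\Ecal .
\]
Finally,
$\frac1{1+|\xi|}\le\frac{3+\xi}{1+\xi^2}+\frac2{|\xi|}\1_{\{\xi<-1\}}$. The
first term integrates to $3\Imm\Phi(\ii)+\Ree\Phi(\ii)$, so
$\Ical_1\le C\Ecal$.

\smallskip\noindent\emph{Step 2: a decomposition of $q$.}
Let $r_l$ and $\kappa_l$ be the values of $r_+$ and $\kappa$ at $\ii l^2$, and
let $d_l=r_l-r_{2l}$. Recall that $r_l\to0$ uniformly. Let $k_*(x)$ be the
largest $l$ with $|d_l(x)|+|\Imm r_l(x)|\ge l/2$, or zero if there is none. By
\eqref{eq:dev1} and \eqref{eq:sum},
\begin{equation}\label{eq:kstar}
 \av{k_*^2}+\sum_ll^2\av{\Theta(d_l/l)}\le C\Ical_1 .
\end{equation}
Take a smooth $\chi:\C\to[0,1]$, equal to one on $B_{1/2}$ and supported in
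$B_1$. With $j$ dyadic, put
\[
 \chi_l=\prod_{j\ge l}\chi(d_j/j),\qquad\chi_{1/2}=0,\qquad
 \pi_l=\chi_l-\chi_{l/2},\qquad U=\sum_l\pi_lr_l .
\]
The $\pi_l$ form a finite partition of unity. By \eqref{eq:riccati} and
summation by parts,
\[
 q=U'+V,\qquad V=\sum_l\pi_l(r_l^2-2\kappa_lr_l)-\sum_l\chi_l'd_l .
\]
Call $l$ \emph{active} at $x$ if $l\le\max\{1,2k_*\}$ and $|d_j|\le j$ for all
$j\ge l$. Every $l$ with $\pi_l>0$ is active, and the values of $r_l$ at two
active indices differ by at most $2k_*$. Hence $|r_l-U|\le2k_*$ for active $l$.

Put $Q=|U|+k_*$, and consider the term of $\chi_l'd_l$ in which the factor with
index $j$ is differentiated. It vanishes unless $l\le j\le k_*$ and $l,j,2j$ are
active. In that case
\[
 |d_j'|=|2\kappa_jr_j-2\kappa_{2j}r_{2j}-d_j(r_j+r_{2j})|\le CjQ,
\]
so the term is at most $ClQ$. Summing over $l\le j\le k_*$, we obtain
\begin{equation}\label{eq:V}
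 V=U^2-2\kappa_1U+O(k_*Q).
\end{equation}

\smallskip\noindent\emph{Step 3: the lower bound.}
Since $r_1-U=\sum_l(1-\chi_l)d_l$ and $\chi_l=1$ for $l>k_*$,
\eqref{eq:kstar} gives $\av{|U-r_1|}\le C\Ical_1$. Now average \eqref{eq:V}. As
$\av V=\av q$ and $\av q+2\kappa_1\av{r_1}=\Phi(\ii)$, we find
\[
 |\av{U^2}|\le C\Ical_1+C\av{k_*|U|}.
\]
Where $k_*=0$ we have $U=r_1$ and $|\Imm r_1|\le1/2$. Elsewhere $2k_*$ is
active, so $|\Imm U|\le3k_*$. Thus $\av{(\Imm U)^2}\le C\Ical_1$. From
$|U|^2=\Ree U^2+2(\Imm U)^2$ and the Cauchy--Schwarz inequality we conclude that
$\av{Q^2}\le C\Ical_1$. By \eqref{eq:V}, $|V|\le C(Q+Q^2)$, and hence
$\Theta(V)\le CQ^2$. The decomposition $q=(\Ree U)'+\Ree V$ gives
$\Ecal_1(q)\le C\Ical_1$.
\end{proof}

\section{Uniqueness and descent for links}\label{sec:links}

This section is deterministic. We show that a mixed Green function attached to
a link is analytic across the real axis, up to an error that does not depend on
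the size of the link. Statement (U) and the descent lemma both follow from
this.

\subsection{Mixed Green functions}

Let $T$ be a link from $q$ to $\tilde q$ on $B_R$. Let
$M\ge\max\{M(q),M(\tilde q)\}$ and $\Lambda=(M\vartheta)^{C_0}$. For
$0\le x\le1$, put
\[
 F^\pm_x(z)=(T(z)\psi_\pm)(\pm x)\,\psi_\mp(0).
\]
By \eqref{eq:weyl} and \eqref{eq:local},
\begin{equation}\label{eq:logF}
 \big|\log|F_x^\pm|\pm\ell+x\Ree\kappa\big|\le3\Lambda\zz^{1/4}.
\end{equation}

\begin{lemma}\label{lem:cauchy}
Let $R'<R$, or $R'=R=\infty$. There are functions $D^\pm_x$, analytic in
$B_{R'}$, such that
\[
 |F_x^\pm-D_x^\pm|\le C\Lambda\zz^{-1/2}\qquad\text{on }B_{R'}\setminus\R .
\]
Moreover, $F_0^+-F_0^-$ extends analytically to $B_R$.
\end{lemma}

\begin{proof}
Let $a_\pm\in\C^2$ be the coordinates of $\psi_\pm$. The Weyl matrix
$\mathsf M=\frac12(a_+a_-^\top+a_-a_+^\top)$ is a matrix Herglotz function, with
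a positive semidefinite measure $\Sigma$. Since the Wronskian is one,
$a_\pm a_\mp^\top-\mathsf M$ is a constant matrix. The vector
$\alpha(z)=(T(z)y)(\pm x)$ is analytic in $B_R$ and real for real $z$. With
$\alpha_0=y(0)=(1,0)^\top$, we have
\[
 g(0)=\alpha_0^\top\mathsf M\alpha_0,\qquad
 \tilde g(\pm x)=\alpha^\top\mathsf M\alpha,\qquad
 F_x^\pm=\alpha^\top\mathsf M\alpha_0+\text{an analytic function}.
\]
For $x=0$ this gives the last claim. It also shows that on $(-R,R)$ the
measures of the Herglotz functions $g(0)$ and $\tilde g(\pm x)$ are
$\dd\mu=\alpha_0^\top\dd\Sigma\,\alpha_0$ and
$\dd\tilde\mu=\alpha^\top\dd\Sigma\,\alpha$, and that
\[
 D_x^\pm(z)=F_x^\pm(z)-\int_{-R'}^{R'}
 \frac{\alpha(\xi)^\top\dd\Sigma(\xi)\,\alpha_0}{\xi-z}
\]
is analytic in $B_{R'}$. By the Cauchy--Schwarz inequality,
$|\alpha^\top\dd\Sigma\,\alpha_0|\le\dd\mu+\dd\tilde\mu$. For $\rho\ge1$,
\eqref{eq:local} gives
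$\mu([-\rho,\rho])\le2\rho\Imm g(0;\ii\rho)\le CM^{C_0}\rho^{1/2}$, and likewise
for $\tilde\mu$. So the integral converges absolutely and is at most
$CM^{C_0}\vartheta\zz^{-1/2}$.
\end{proof}

Combining the lemma with \eqref{eq:logF}, we see that the subharmonic function
$h=\log^+|D_x^\pm|$ satisfies
\begin{equation}\label{eq:subharmonic}
 \big|h-(\mp\ell-x\Ree\kappa)^+\big|\le C\Lambda\zz^{1/4}.
\end{equation}

\subsection{Uniqueness}

The maps $T(z)$ also link $\tau_yq$ to $\tau_y\tilde q$, with multiplier
\begin{equation}\label{eq:shift}
 \lambda_y=\lambda\exp\int_0^y\Big(\frac1{2\tilde g}-\frac1{2g}\Big)\dd x .
\end{equation}
By \eqref{eq:local}, the phase changes by $O(\vartheta^{C_0}\zz^{1/4})$, with a
constant depending on $y,q,\tilde q$. Hence Definition~\ref{def:link} is
invariant under translations.

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
Given two evolutions of the same datum, compose one link with the inverse of
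the other. It thus suffices to show that \eqref{eq:evolution} with $t=0$ implies
$\tilde q=q$.

Let $0<x\le1$. By \eqref{eq:subharmonic} and Lemma~\ref{lem:domar}, the entire
functions $D_x^\pm$ have order at most $1/2$. On the imaginary axis
$\ell=o(\Ree\kappa)$, so $F_x^\pm$ and $D_x^\pm$ tend to zero there by
\eqref{eq:logF}. The Phragm\'en--Lindel\"of principle in the right and left
half-planes gives $D_x^\pm=0$. Letting $x\downarrow0$, we get
$|F_0^\pm|\le C\Lambda\zz^{-1/2}$. The same argument now shows that the entire
function
\[
 F_0^+-F_0^-=(\lambda^{-1}-\lambda)\sqrt{\tilde g(0)}\sqrt{g(0)}
\]
vanishes, so $\lambda^2=1$. By translation, $\lambda_y^2=1$ for every $y$, and
\eqref{eq:shift} gives $\tilde g=g$. Then $\tilde\psi_+=\psi_+$, and hence
$\tilde q=q$.
\end{proof}

\subsection{Descent by one dyadic scale}

Let $\omega_k=k^2/|\Imm z|$. If $k\ge2$ and $|z|\le k^2/2$, then
$\vartheta\le\omega_k$ and $\Ree\kappa\ge k/(2\omega_k)$. Fix $p\ge C_0$. A link
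on $B_{k^2}$ has \emph{type $(\delta,\sigma)$ at scale $k$} if
\[
 |\ell(z)|\le\delta\Ree\kappa+\sigma k\,\omega_k^p,
 \qquad z\in B_{k^2/4}\setminus\R .
\]
The first term is the phase of a translation by $\delta$. The next lemma trades
half of the second term for a small additional translation.

\begin{lemma}\label{lem:descent}
There is $C_1=C_1(p)$ with the following property. Suppose that a link has type
$(\delta,\sigma)$ at a scale $k\ge4$, where $\delta\ge0$,
\[
 \sigma\ge C_1M^{C_0}k^{-1/2}\qquad\text{and}\qquad\delta+C_1\sigma\le1 .
\]
Then it has type $(\delta+C_1\sigma,\sigma/2)$ at scale $k/2$.
\end{lemma}

\begin{proof}
Take $x=\delta+C_1\sigma$ and $R'=k^2/4$ in \eqref{eq:subharmonic}. On
$B_{R'}\setminus\R$,
\[
 (|\ell|-x\Ree\kappa)^+
 \le\sigma k\Big(\omega_k^p-\frac{C_1}{2\omega_k}\Big)^+
 \le\frac{2\sigma k}{C_1}\,\omega_k^{2p+1},
 \qquad
 \Lambda\zz^{1/4}\le\frac{\sigma k}{C_1}\,\omega_k^p .
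\]
Lemma~\ref{lem:domar} gives $h\le C_p\sigma k/C_1$ on $B_{k^2/8}$. Using
\eqref{eq:subharmonic} again, for both signs, we find there
\[
 |\ell|\le x\Ree\kappa+C_p'C_1^{-1}\sigma k\,\omega_k^p .
\]
Since $\omega_k=4\omega_{k/2}$, it suffices to take $C_1=4^{p+1}C_p'$.
\end{proof}

\section{Truncated generators and the phase bound}\label{sec:flows}

Here we prove statements (E) and (P). We construct flows that approximate KdV
on smooth periodic functions and estimate their currents by conserved
quantities. Lemma~\ref{lem:descent} then sums these estimates over the scales.

\subsection{The truncated flows}

Let $q(t)$ and $\beta(t,x;z)$ be smooth and periodic in $x$, with $\beta$
analytic in $z\in B_R$ and real for real $z$. Suppose that
\begin{equation}\label{eq:compatible}
 \partial_tq=-\tfrac12\beta'''+2(q-z)\beta'+q'\beta .
\end{equation}
Then the equation $\partial_t\psi=\beta\psi'-\frac12\beta'\psi$ carries
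solutions of $L_{q(0)}\psi=z\psi$ to solutions of $L_{q(t)}\psi=z\psi$. On
Cauchy data it is a trace-free linear ODE, analytic in $z$. It commutes with
translation by the period, so it preserves Floquet solutions and their
multipliers. Hence $w$ is conserved and the propagator is a link on $B_R$.
Quotients of transported solutions satisfy $\partial_tf=\beta f'$. By
\eqref{eq:weyl}, this gives, for every $x$,
\begin{equation}\label{eq:phase}
 \log\lambda+\int_0^x\Big(\frac1{2g(t)}-\frac1{2g(0)}\Big)\dd x'
 =\int_0^t\frac{\beta}{2g}(t',x)\,\dd t' ,
\end{equation}
where $g(t)$ is the Green function of $q(t)$. By Proposition~\ref{prop:energy}
and Lemma~\ref{lem:energy}(ii), any such flow that commutes with translations
satisfies
\begin{equation}\label{eq:E}
 \E e_k(q(t))\le C\,\E\Ical_k\le C\,\E e_k(q(0))
\end{equation}
on smooth periodic fields. KdV corresponds to $\beta=2q+4z$, so (E) holds.

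Let $G=2\kappa g$. For $q$ in a bounded set of smooth periodic functions and
$|z|\ge1$, the classical expansion holds in the form
\begin{equation}\label{eq:expansion}
 G=1+\frac q{2z}+\frac{3q^2-q''}{8z^2}+O(\vartheta^C|z|^{-3}),
\end{equation}
with an absolute exponent. If $|z|$ is below a large power of $M\vartheta$, this
follows from \eqref{eq:local}. Otherwise $|r_\pm|\le\frac12\Ree\kappa$. Let
$r^a_\pm$ be the formal solution of \eqref{eq:riccati}, truncated after the
order $\kappa^{-5}$. The bounded function $f=r_\pm-r^a_\pm$ solves
$\pm f'=(2\kappa-r_\pm-r_\pm^a)f+O(|\kappa|^{-5})$. Hence
$f=O(\vartheta|\kappa|^{-6})$, which gives \eqref{eq:expansion}.

For $k\ge2$ and a large absolute integer $P$, put
$W(\zeta)=(1-k^4/\zeta^2)^P$. On the circle $|\zeta|=k^2$ we have
$|W|=(2|\Imm\zeta|/k^2)^P$. We choose $P$ so that $W$ absorbs the losses in
$\zeta$ that occur in this section; their exponents do not depend on $P$.
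Define
\begin{equation}\label{eq:flow}
 \partial_tq=\frac1{2\pi\ii}\oint_{|\zeta|=k^2}8\zeta W(\zeta)G'(\zeta)\,\dd\zeta,
 \qquad
 \beta_k(z)=\frac1{2\pi\ii}\oint_{|\zeta|=k^2}
 \frac{4\zeta W(\zeta)G(\zeta)}{\zeta-z}\,\dd\zeta .
\end{equation}
The identity $g'''=4(q-\zeta)g'+2q'g$ shows that \eqref{eq:compatible} holds for
$z\in B_{k^2}$. Expanding at $\zeta=\infty$, we find for these $z$
\begin{equation}\label{eq:residues}
 \frac1{2\pi\ii}\oint\frac{\zeta W}{\zeta-z}\,\dd\zeta=z,\qquad
 \frac1{2\pi\ii}\oint\frac{W}{\zeta-z}\,\dd\zeta=1,\qquad
 \oint W\,\dd\zeta=0 .
\end{equation}

\begin{lemma}\label{lem:flows}
For smooth periodic data, \eqref{eq:flow} has a unique global smooth periodic
solution $q_k(t)$. As $k\to\infty$, it converges in $C^\infty$ to the KdV
solution $q(t)$, locally uniformly in $t$. The phase $\ell_k$ of its link $T_k$
converges pointwise to the phase $\ell$ of the KdV link.
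\end{lemma}

\begin{proof}
Fix $k$, and let $q$ range over a bounded subset of $C^m$ of the circle,
$m\ge1$. By \eqref{eq:harnack}, $g(\zeta)=O(|\Imm\zeta|^{-1})$ on the contour.
The rows of the resolvent kernel have squared $L^2$ norm $\Imm g/\Imm\zeta$. By
the resolvent identity, $q\mapsto g(\zeta)$ is therefore Lipschitz in the
supremum norm, with constant $O(|\Imm\zeta|^{-2})$. The linear third-order
equation for $g$ upgrades both bounds to $C^{m+2}$. Thus \eqref{eq:flow} is a
locally Lipschitz ODE in $C^m$ that preserves smoothness. It conserves $w$, and
hence the polynomial integrals of KdV, which are the coefficients in the
expansion of $w$ at infinity. These bound all Sobolev norms on the circle,
uniformly in $k$ and $t$.

By \eqref{eq:expansion} and \eqref{eq:residues}, for fixed $z$,
\[
 \partial_tq_k=\big(3q_k^2-q_k''+O(k^{-2})\big)',\qquad
 \beta_k=2q_k+4z+O(k^{-2}).
\]
The Arzel\`a--Ascoli theorem and uniqueness of smooth periodic KdV solutions
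give $q_k\to q$. Then \eqref{eq:phase} gives $\ell_k\to\ell$.
\end{proof}

\subsection{The current at one scale}

\begin{lemma}\label{lem:current}
Let $q$ be smooth and periodic, and let $\varphi\in C_c^\infty(\R)$ be a
probability density. For nonreal $z$ with $|z|\le k^2/2$,
\[
 \Big\langle\Big|\varphi*\Big(\frac{\beta_k(z)}{2g(z)}-4z\kappa\Big)\Big|
 \Big\rangle
 \le Ck\,\omega_k^C\big(\widetilde\Delta_k
 +\|\varphi'\|_{L^1}(1+\widetilde\Delta_k)\big).
\]
\end{lemma}

\begin{proof}
Rescale the contour to the unit circle and put
$\mathfrak d=\widetilde\Delta_k/k^2$. For $\zeta$ on this circle let
$\theta=|\Imm z\,\Imm\zeta|$. We write $f\equiv0$ if $f=f_1'+f_2$ with periodic
$f_1,f_2$ such that
\[
 \av{|f_1|}\le C\theta^{-C}(\mathfrak d^{1/2}+\mathfrak d),\qquad
 \av{|f_2|}\le C\theta^{-C}\mathfrak d .
\]

Suppose first that $z$ and $\zeta$ lie in opposite half-planes. Put
$c=\kappa(\zeta)-\kappa(z)$ and $d=r_\pm(z)-r_\pm(\zeta)$. Then $c$ and
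$c+d=m_\pm(z)-m_\pm(\zeta)$ lie in the half-plane of $z$. Subtracting the two
Riccati equations gives
\[
 2\kappa(z)r_\pm(z)-2\kappa(\zeta)r_\pm(\zeta)
 =\pm c\,\Big(\log\frac{c+d}c\Big)'
 +\big(\kappa(z)+\kappa(\zeta)\big)\frac{d^2}{c+d}.
\]
Where $|d|\le|c|/2$, the logarithm is $O(|d/c|)$ and the fraction is
$O(|d^2/c|)$. Elsewhere we use $|c+d|\ge|\Imm m_\pm(z)|$ to bound both by
$C\theta^{-C}(|d|+\mathfrak b_\pm)$, with $\mathfrak b_\pm$ evaluated at $z$ or
$\bar z$. By \eqref{eq:coercive}, \eqref{eq:harnack} and \eqref{eq:dev1}, the
right side is $\equiv0$. Adding the two signs, we obtain
\begin{equation}\label{eq:linear}
 \kappa(z)s(z)\equiv\kappa(\zeta)s(\zeta).
\end{equation}
For points in the same half-plane, \eqref{eq:linear} follows by passing through
$\bar\zeta$.

Next, $1/G=1+\kappa s/(2z)$ by \eqref{eq:riccati}, and
$|G(\zeta)/G(z)|\le C\theta^{-C}$ by \eqref{eq:harnack}. We use Taylor's formula
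where $s(z)$ and $s(\zeta)$ are small, and this bound elsewhere, to get
\[
 \Big|\frac{G(\zeta)}{G(z)}-1-\frac{\kappa(z)s(z)}{2z}
 +\frac{\kappa(\zeta)s(\zeta)}{2\zeta}\Big|
 \le C\theta^{-C}\big(\Theta(s(z))+\Theta(s(\zeta))\big).
\]
By \eqref{eq:dev2} and \eqref{eq:linear},
\[
 \frac\zeta{\zeta-z}\,\frac{G(\zeta)}{G(z)}
 \equiv\frac\zeta{\zeta-z}+\frac{\kappa(z)s(z)}{2z}.
\]
Multiply by $4\kappa(z)W(\zeta)/(2\pi\ii)$ and integrate over the circle. The
left side gives $\beta_k/(2g)$. By \eqref{eq:residues}, the right side gives
$4z\kappa$. Undoing the scaling multiplies the error by $k^3$, and the rescaled
density has derivative of $L^1$ norm $\|\varphi'\|_{L^1}/k$.
\end{proof}

\subsection{Summation over the scales}

We enlarge $C_0$ so that it exceeds the exponent in Lemma~\ref{lem:current}, and
fix $p=C_0+2$. Let $\Rcal(\varpi)$ be the set of
$(t,q,\tilde q)\in\R\times\X_0^2$ for which some link on $\C$ satisfies
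\eqref{eq:evolution} with this $p$ and the function $\varpi$.

\begin{proposition}\label{prop:phase}
Let $\varepsilon_k\downarrow0$ and $t_*,\eta>0$. There is a bounded function
$\varpi$, tending to zero at infinity, such that
\[
 \mathbb P\big((t,q,q(t))\in\Rcal(\varpi)\big)\ge1-\eta
\]
for all $|t|\le t_*$ and all smooth periodic fields with
$\E e_k(q)\le\varepsilon_k$ for every $k$.
\end{proposition}

\begin{proof}
Constants may now depend on $t_*$ and $\varepsilon_1$. Let $a=1/(16C_0)$.

\smallskip\noindent\emph{Step 1: a single scale.}
Let $\varphi_k=k^{-a}\varphi(\cdot/k^a)$, where $\varphi$ is a smooth even
probability density supported in $[-1,1]$. Along $q_k$, define
\[
 H_k(z)=\int_0^t\!\!\int\varphi_k
 \Big(\frac{\beta_k}{2g}-4z\kappa\Big)\dd x\,\dd t',\qquad
 Z_k=k^{-5}\iint_{B_{k^2/2}}|H_k|\,\omega_k^{-C_0},
\]
the last integral being with respect to area. Each $q_k(t')$ is stationary and
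has the same $\widetilde\Delta_k$ as $q$. Fubini's theorem and
Lemma~\ref{lem:current} give $\E Z_k\le C(\E\widetilde\Delta_k+k^{-a})$. Put
$\alpha_k=Z_k+k^{-a}$ and $A_k=\sum_{l\ge k}\alpha_l$. By \eqref{eq:sum} and
\eqref{eq:E},
\begin{equation}\label{eq:tail}
 \E A_k\le C(\varepsilon_k+k^{-a}).
\end{equation}
As $H_k$ is analytic off the real axis, the mean value property gives
$|H_k|\le CZ_kk\,\omega_k^p$ on $B_{k^2/4}$.

Let $M_k$ be the largest of $M(\tau_yq)$, $M(\tau_yq_k(t))$ and
$M(\tau_yq(t))$, over integers $|y|\le k^a$. By \eqref{eq:E},
$\mathbb P(M_k>k^{2a})\le Ck^{-a}$. Suppose that $M_k\le k^{2a}$, and integrate
\eqref{eq:phase} against $\varphi_k$. By \eqref{eq:local}, the spatial integral
on the left contributes at most $Ck^{a+1/8+1/2}\omega_k^{C_0}$. Therefore
\begin{equation}\label{eq:onescale}
 |\ell_k-4t\Ree(z\kappa)|\le C\alpha_kk\,\omega_k^p
 \qquad\text{on }B_{k^2/4}\setminus\R .
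\end{equation}

Let $c>0$ be small. By \eqref{eq:tail} and Markov's inequality, there are scales
$K_1<K_2<\cdots$, depending only on $(\varepsilon_k),t_*,\eta,c$, such that with
probability at least $1-\eta$
\[
 M_k\le k^{2a}\quad(k\ge K_1),\qquad A_{K_j}\le c\,2^{-j}\quad(j\ge1).
\]
We take $K_1$ large and work on this event.

\smallskip\noindent\emph{Step 2: descent.}
Let $k'$ be a scale so large that $M(q_{k'}(t))\le2M(q(t))$. For
$K_1\le k\le k'$, the map $T_{k'}T_k^{-1}$ links $q_k(t)$ to $q_{k'}(t)$ on
$B_{k^2}$. We claim that it has type $(\delta_k,\sigma_k)$ at scale $k$, where
$\delta_{k'}=0$, $\sigma_{k'}=\alpha_{k'}$ and
\[
 \delta_{k/2}=\delta_k+C_1\sigma_k,\qquad
 \sigma_{k/2}=\tfrac12\sigma_k+C(\alpha_k+\alpha_{k/2}).
\]
This recursion gives $\delta_k+C_1\sigma_k\le C'A_k$, which is at most one if
$c$ is small. Also
$\sigma_k\ge k^{-a}\ge C_1(2k^{2a})^{C_0}k^{-1/2}$ if $K_1$ is large. So
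Lemma~\ref{lem:descent} applies at every step. By \eqref{eq:onescale},
$T_kT_{k/2}^{-1}$ has type $(0,C(\alpha_k+\alpha_{k/2}))$ at scale $k/2$.
Composing the two links proves the claim by downward induction.

Add \eqref{eq:onescale} and let $k'\to\infty$. By Lemma~\ref{lem:flows},
\[
 |\ell-4t\Ree(z\kappa)|\le CA_k\,k\,\omega_k^p
 \qquad\text{on }B_{k^2/4}\setminus\R,\quad k\ge K_1 .
\]
For each $z$ choose the smallest such $k$, so that
$k^2\le\max\{K_1^2,16|z|\}$. This gives \eqref{eq:evolution}, with $\varpi$
determined by the scales $K_j$.
\end{proof}

\section{Compactness and identification of the limit}\label{sec:limit}

We check that the phase bound survives passage to the limit, and then prove the
main results.

\begin{lemma}\label{lem:closed}
The set $\Rcal(\varpi)$ is relatively closed in $\R\times\X_0^2$.
\end{lemma}

\begin{proof}
Consider a sequence in $\Rcal(\varpi)$ with limit in $\R\times\X_0^2$, and let
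$\mathsf T_j$ be the matrices of the links. The coordinates of $\psi_\pm$ are
$\sqrt{g(0)}\,(1,\pm n_\pm(0))$. By \eqref{eq:local} and \eqref{eq:evolution},
$0\le\log\|\mathsf T_j\|\le C'\vartheta^p\zz^{3/2}$ with $C'$ independent
of~$j$. By Lemma~\ref{lem:domar} and Montel's theorem, a subsequence converges
locally uniformly on $\C$. By Lemma~\ref{lem:lp}, the limit is a link between
the limiting potentials, and the phases converge pointwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) Let $\E e_k(q)\le\varepsilon_k\downarrow0$, and take $q_N$ from
Lemma~\ref{lem:energy}(iii). By \eqref{eq:E} and Lemma~\ref{lem:energy}(i), the
laws of $(q_N,q_N(t))$ have a limit point $\Pi$. Its first marginal is the law
of $q$. Both marginals are stationary, so $\Pi(\X_0^2)=1$. By
Proposition~\ref{prop:phase}, Lemma~\ref{lem:closed} and the portmanteau
theorem, the section of $\Rcal(\varpi)$ at $t$ has $\Pi$-measure at least
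$1-\eta$.

This section is Borel, and by Theorem~\ref{thm:unique} it projects injectively
to the first factor. By the Lusin--Souslin theorem it is the graph of a Borel
map on a Borel set. Letting $\eta\downarrow0$, we see that $S_tq$ exists almost
surely, is measurable, and that $\Pi$ is the law of $(q,S_tq)$. In particular,
\begin{equation}\label{eq:uniform}
 \mathbb P\big((t,q,S_tq)\in\Rcal(\varpi)\big)\ge1-\eta,\qquad|t|\le t_*,
\end{equation}
with $\varpi$ depending only on $(\varepsilon_k),t_*,\eta$. The energy bound
follows from \eqref{eq:E} and Fatou's lemma. Commutation with translations
follows from \eqref{eq:shift}. The group law follows by composing links and
applying Theorem~\ref{thm:unique}.

(ii) By Lemma~\ref{lem:energy}(i), one sequence $(\varepsilon_k)$ serves for $q$
and all $q_j$. By (i) and the same lemma, the fields $S_{t_j}q_j$ are tight, with
uniformly integrable energy. Consider a limit point in law of
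$(q_j,S_{t_j}q_j,q,S_tq)$. Its first and third components agree. By
\eqref{eq:uniform} and Lemma~\ref{lem:closed}, its second and fourth components
are almost surely KdV evolutions of this potential at time $t$. They agree by
Theorem~\ref{thm:unique}. Hence $S_{t_j}q_j\to S_tq$ in probability.

(iii) Apply Proposition~\ref{prop:phase} to a uniform translate of a smooth
periodic function, and use translation invariance. The approximation is
Lemma~\ref{lem:energy}, parts (iii) and (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:L2}]
Write $\|q\|^2=\E\int_0^1q^2$. The approximations of
Lemma~\ref{lem:energy}(iii) satisfy $\|q_N(t)\|=\|q_N\|\le\|q\|$ and
$q_N(t)\to S_tq$ in probability. By lower semicontinuity, $\|S_tq\|\le\|q\|$.
Applying this to $S_tq$ and $-t$ gives equality. For every bounded interval $J$,
$q_N(t)$ converges to $S_tq$ weakly in $L^2(\Omega\times J)$ and the norms
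converge, so the convergence is strong. The same argument and
Theorem~\ref{thm:main}(ii) give continuity in $t$. By dominated convergence,
$q_N(t)\to S_tq$ in $L^2(\Omega\times[-t_*,t_*]\times J)$. A subsequence
converges almost surely in $L^2_{\rm loc}(\R^2)$, and \eqref{eq:kdv} passes to
the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thermo}]
The flow of \cite{KT} is the continuous extension of the classical flow to
periodic $H^{-1}$. Apply Theorem~\ref{thm:main}(ii) to mollifications of a
uniform translate of a periodic datum. This shows that the flow of \cite{KT}
agrees with $S_t$. By Skorokhod's representation we may assume that $q_N\to q$
almost surely, and Theorem~\ref{thm:main}(ii) completes the proof.
\end{proof}

\appendix

\section{Comparison with other notions of solution}\label{app}

This appendix is not used in the proofs of the main results. In \cite{KMV},
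rough solutions are described by the equation
\begin{equation}\label{eq:green}
 \partial_t\frac1{2g}=\Big(\frac{q+2z}{g}\Big)' .
\end{equation}
For solutions in $C_tH^{-1}$, uniqueness in this class is due to Ouyang
\cite{Ou}. We check that \eqref{eq:green} is consistent with
Definition~\ref{def:link}.

\begin{proposition}\label{prop:green}
Let $q\in C(\R;\X)$, with $q(t)\in\X_0$ for $t=0$ and for almost every $t$.
Suppose that \eqref{eq:green} holds in $\mathcal D'(\R^2)$ for $z$ in a set with
an accumulation point in the upper half-plane. Then $q(t)$ is the KdV evolution
of $q(0)$ at every time $t$ with $q(t)\in\X_0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:local} and \eqref{eq:riccati}, $g^{\pm1}$ is bounded in
$H^1_{\rm loc}$, locally uniformly in $t$ and $z$. So \eqref{eq:green} holds for
all nonreal $z$, by analyticity and conjugation. It shows that $g$ extends
continuously to all times. By Lemma~\ref{lem:lp}, the extension is the Green
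function whenever $q(t)\in\X_0$, and \eqref{eq:weyl} defines solutions
$\psi_\pm(t)$ at every time. Equation \eqref{eq:green} says that
\eqref{eq:phase}, with $\beta=2q+4z$, defines a number $\lambda$ independent
of~$x$. Set $T(t)\psi_\pm(0)=\lambda^{\mp1}\psi_\pm(t)$. A quotient $f$ of
transported solutions is a M\"obius function of
$\lambda^2\psi_-(t)/\psi_+(t)$. By the chain rule, which is valid here since
$\beta\in H^{-1}_{\rm loc}$ and $f\in H^2_{\rm loc}$, it satisfies
$\partial_tf=\beta f'$ away from its poles.

We next extend $T(t)$ across a real point $z_0$. Fix a time $t_0$ and a compact
interval $J$ on which $y_1(t_0;z_0)\ne0$. For $\mathsf A\in SL_2(\C)$ near the
identity, let $f_{\mathsf A}$ be the quotient of the second and first entries of
$y(t;z)\mathsf A$. The differential of $\mathsf A\mapsto f_{\mathsf A}$ at the
identity has range spanned by $1,f,f^2$, where $f=y_2/y_1$. So for suitable
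$\chi_1,\chi_2,\chi_3\in C_c^\infty(J)$, the numbers
$\gamma_j=\int\chi_jf_{\mathsf A}$ are local coordinates for $\mathsf A$, for
all $(t,z)$ near $(t_0,z_0)$. In these coordinates the matrix of
$T(t)T(t')^{-1}$ solves
\[
 \dot\gamma_j=\int(2q+4z)\chi_jf_{\mathsf A}'\,\dd x,
\]
starting from the identity at $t=t'$. Here $f'_{\mathsf A}$ is the inverse
square of a solution, and so lies in $H^1(J)$. The right side is continuous in
$t$ and analytic in $(\gamma,z)$. Hence $T(t)T(t')^{-1}$ is analytic near $z_0$
for $t,t'$ near $t_0$. Composing finitely many such maps shows that $T(t)$ is a
link on $\C$.

Finally, by \eqref{eq:riccati},
\[
 \frac{\beta}{2g}-4z\kappa=\kappa\big((r_+-r_-)'+r_+^2+r_-^2\big)-qs,
 \qquad s'=\frac{r_+-r_-}{g}.
\]
Test this against a smooth probability density supported in $(-1,1)$. On compact
time intervals the result is bounded by a constant times
$\vartheta^{C_0}\zz^{1/2}\sum_\pm(\|r_\pm\|_{L^2}+\|r_\pm\|_{L^2}^2)$. By
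compactness of the path, we can decompose $q(t)=u'+v$ with $\|u\|_{L^2}$
uniformly as small as we wish and $\|v\|_{L^1}$ uniformly bounded. Then
\eqref{eq:localL2}, \eqref{eq:local} and \eqref{eq:phase} give
\eqref{eq:evolution}.
\end{proof}

The white noise solutions of \cite{KMV} are continuous in $\X$, are white noise
at each time, and satisfy \eqref{eq:green} by \cite[Corollary~7.4]{KMV}; see
\cite[Section~2.2]{ZL} for the identification of their Green function. They
therefore agree with $S_t$.

The same holds for a random solution $q\in C(\R;C^3_{\rm loc})$ whose law is
invariant under spatial translations. By recurrence, there are unit intervals
tending to $\pm\infty$ on which $q,q',q''$ are uniformly bounded for
$|t|\le t_*$. Along these intervals $(\psi_\pm,\psi_\pm')\to0$ at time zero, so
the same is true for the transported solutions $\Psi_\pm$. Since
$(\Imm\overline\Psi\Psi')'=-\Imm z\,|\Psi|^2$, the function $\Psi_\pm$ is square
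integrable at $\pm\infty$. This gives \eqref{eq:phase}, and hence
\eqref{eq:green}.

\begin{thebibliography}{99}
\bibitem{Ben} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem},
Comm. Math. Phys. 218 (2001).
\bibitem{CKV} A. Chapouto, R. Killip and M. Vi\c san, \emph{Bounded solutions of
KdV: uniqueness and the loss of almost periodicity}, arXiv:2209.07501.
\bibitem{DG} D. Damanik and M. Goldstein, \emph{On the existence and uniqueness
of global solutions for the KdV equation with quasi-periodic initial data},
J. Amer. Math. Soc. 29 (2016).
\bibitem{dB} L. de Branges, \emph{Hilbert spaces of entire functions},
Prentice-Hall, 1968.
\bibitem{Dom} Y. Domar, \emph{On the existence of a largest subharmonic minorant
of a given function}, Ark. Mat. 3 (1957).
\bibitem{EGNT} J. Eckhardt, F. Gesztesy, R. Nichols and G. Teschl,
\emph{Weyl--Titchmarsh theory for Sturm--Liouville operators with distributional
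potentials}, Opuscula Math. 33 (2013).
\bibitem{FKV} J. Forlano, R. Killip and M. Vi\c san, \emph{Invariant measures for
mKdV and KdV in infinite volume}, preprint, 2024.
\bibitem{GK} I. Gy\"ongy and N. Krylov, \emph{Existence of strong solutions for
It\^o's stochastic equations via approximations}, Probab. Theory Related Fields
105 (1996).
\bibitem{JM} R. Johnson and J. Moser, \emph{The rotation number for almost
periodic potentials}, Comm. Math. Phys. 84 (1982).
\bibitem{KT} T. Kappeler and P. Topalov, \emph{Global wellposedness of KdV in
$H^{-1}(\mathbb T,\mathbb R)$}, Duke Math. J. 135 (2006).
\bibitem{KMV} R. Killip, J. Murphy and M. Vi\c san, \emph{Invariance of white
noise for KdV on the line}, Invent. Math. 222 (2020).
\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$},
Ann. of Math. 190 (2019).
\bibitem{KKZ} X. Kong, S. Kotani and S. Zhang, \emph{Global flows for the KdV
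hierarchy with initial conditions having no restriction on Schr\"odinger
spectra}, arXiv:2611.29422.
\bibitem{Kot84} S. Kotani, \emph{Ljapunov indices determine absolutely continuous
spectra of stationary random one-dimensional Schr\"odinger operators}, in
Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984.
\bibitem{Kot} S. Kotani, \emph{Construction of KdV flow: a unified approach},
arXiv:2107.05428.
\bibitem{Mol} L. Molinet, \emph{Sharp ill-posedness results for the KdV and mKdV
equations on the torus}, Adv. Math. 230 (2012).
\bibitem{NZZ} P. T. Nam, R. Zhu and X. Zhu, \emph{Dynamical classical-field limit
of bosonic Gibbs states: Renormalized Hartree NLS correlations in 2D and 3D},
arXiv:2608.26477.
\bibitem{Ou} Z. Ouyang, \emph{Unconditional uniqueness of KdV and mKdV Green
solutions at low regularity}, arXiv:2611.09885.
\bibitem{Rem} C. Remling, \emph{Toda maps, cocycles, and canonical systems},
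J. Spectr. Theory 9 (2019).
\bibitem{Ryb} A. Rybkin, \emph{On the evolution of a reflection coefficient under
the Korteweg--de Vries flow}, J. Math. Phys. 49 (2008).
\bibitem{Sch} R. Schippa, \emph{Low-regularity well-posedness for dispersive
equations with derivative nonlinearity and quasi-periodic initial data},
arXiv:2608.09470.
\bibitem{Tsu} K. Tsugawa, \emph{Local well-posedness of the KdV equation with
quasi periodic initial data}, arXiv:1110.0046.
\bibitem{Wei} T. Weidl, \emph{On the Lieb--Thirring constants $L_{\gamma,1}$ for
$\gamma\ge1/2$}, Comm. Math. Phys. 178 (1996).
\bibitem{Zak} V. E. Zakharov, \emph{Turbulence in integrable systems},
Stud. Appl. Math. 122 (2009).
\bibitem{ZL} L. Zhang and B. Liu, \emph{Mixing of the white noise KdV flow on the
line}, arXiv:2612.17147.
\bibitem{Zh} S. Zhang, \emph{Asymptotics of Titchmarsh--Weyl functions near the
real axis and an application to the KdV hierarchy}, arXiv:2608.06034.
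\end{thebibliography}

\end{document}
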